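\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FIs}{\mathtt{FI}\sharp}
\newcommand{\fall}[2]{(#1)^{\underline{#2}}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}

\title[Equivariant log concavity in orbit configuration spaces]{A generating function proof of equivariant log concavity in orbit configuration spaces}
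\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomology of the space of $n$ ordered points in $\R^d$ is strongly equivariantly log concave as a representation of the symmetric group, for all $n$, all $d\geq2$ and in all degrees. For even $d$ this is the braid matroid case of a conjecture of Gedeon, Proudfoot and Young on Orlik--Solomon algebras. For odd $d$ it was conjectured by Matherne, Miyata, Proudfoot and Ramos. We prove the same for the orbit configuration spaces of roots of unity acting on $\C^\times$, which include the Coxeter arrangements of type B. The proof factors the generating function of the tensor squares of cohomology into an infinite product, and shows that every factor carries an action of $\GL_2$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a finite group $G$ acts freely on a space $X$. The orbit configuration space $\Conf^n_G(X)\subseteq X^n$ consists of the tuples whose coordinates lie in $n$ different orbits, and its cohomology is a representation of the wreath product $W_n:=G^n\rtimes\sym_n$. This paper concerns two families:
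\begin{enumerate}
\item[(I)] $X=\R^d$ with $d\geq2$ and $G$ trivial, giving the classical configuration spaces;
\item[(II)] $X=\C^\times$, so $d=2$, with $G$ the group of $r$-th roots of unity. This gives the Dowling arrangements, and for $r=2$ the Coxeter arrangements of type B.
\end{enumerate}
In both, the cohomology lives in degrees divisible by $d-1$, and we write
\[
A^i_n:=H^{i(d-1)}(\Conf^n_G(X);\C).
\]
The numbers $\dim A^i_n$ are the coefficients of a real-rooted polynomial, so they form a log concave sequence. We show that these inequalities hold for the representations themselves.

\begin{introthm}[\textbf{Equivariant log concavity}]\label{thm:A}
In families \textup{(I)} and \textup{(II)}, let $i\leq j\leq k\leq l$ with $i+l=j+k$. Then for every $n$, the $W_n$-representation $A^i_n\otimes A^l_n$ is isomorphic to a subrepresentation of $A^j_n\otimes A^k_n$.
\end{introthm}

This property is called \emph{strong equivariant log concavity}. It compares Kronecker products of large representations, whose irreducible decompositions are not known.

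\subsection{A product decomposition for tensor squares}
Bibby and Gadish \cite{BG} assemble the homology of all the spaces $\Conf^n_G(X)$ into a $G$-twisted commutative algebra (GTCA). For our two families they factor it into an infinite product of free GTCAs, and they use the factors to study representation stability. We apply their point of view to the tensor squares $A_n\otimes A_n$, where the factors turn out to have an extra symmetry.

Let the diagonal matrix $\operatorname{diag}(a,b)\in\GL_2$ act on $A^i_n\otimes A^j_n$ by $a^{n-i}b^{n-j}$.

\begin{introthm}[\textbf{Product decomposition with $\GL_2$-symmetry}]\label{thm:B}
In families \textup{(I)} and \textup{(II)} there are finite dimensional representations $C_m$ of $W_m\times\GL_2$, for $m\geq1$, with the following property. For every $n$, the representation $A_n\otimes A_n$ of $W_n$ and the diagonal torus is isomorphic to the $n$-th term of the free GTCA
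\[
\bigotimes_{m=1}^\infty \Sym(C_m).
\]
In particular, the torus action on $A_n\otimes A_n$ extends to an action of $\GL_2$ that commutes with $W_n$.
\end{introthm}

When $d$ is even, $\Sym$ is taken in the graded sense, with vectors of odd $\GL_2$-degree being odd. Theorem \ref{thm:A} follows from Theorem \ref{thm:B} because the weight multiplicities of a $\GL_2$-representation are unimodal. One can also choose the embeddings compatibly with stabilization.

\begin{introcor}[\textbf{Compatibility with representation stability}]\label{cor:C}
In family \textup{(I)}, with $i,j,k,l$ as in Theorem \ref{thm:A}, there is an embedding of $\FIs$-modules $A^i_\bullet\otimes A^l_\bullet\hookrightarrow A^j_\bullet\otimes A^k_\bullet$.
\end{introcor}

The factors $C_m$ are much easier to handle than $A_n\otimes A_n$. Their characters vanish except on elements whose cycles all have the same length, and in family (I) they are close to multiples of the regular representation. Theorem \ref{thm:B} thereby becomes an inequality between two weighted counts of trees, which we prove by hand.

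\subsection{Relation to previous work}
Adiprasito, Huh and Katz \cite{AHK} proved that the Betti numbers of the Orlik--Solomon algebra of any matroid are log concave. Gedeon, Proudfoot and Young \cite[\S5]{GPY} conjectured that this holds equivariantly, and proved it for uniform matroids. Theorem \ref{thm:A} proves their conjecture for braid matroids and for Dowling matroids of cyclic groups.

Matherne, Miyata, Proudfoot and Ramos \cite{MMPR} singled out the configuration spaces of $\C$ and of $\R^3$. Using representation stability and a computer, they verified the conjecture for these spaces in total degree $j+k\leq14$. Homan \cite{Homan} has studied it further through the $\FIs$-module structure. We know of no earlier proof in all degrees. The conjectures of \cite{MMPR} also cover the quotients $\Conf^n(\C)/\C^\times$ and $\Conf^n(SU_2)/SU_2$. We do not treat these two spaces, nor general matroids.

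The character formulas that we start from are due to Lehrer \cite{Lehrer87,Lehrer95} and to Sundaram and Welker \cite{SW}. The polynomials $H_m$ below are the classical enumerators of rooted hypermaps, see \cite{Cori}. Our formula for $C_m$ is a signed analogue of the Mednykh--Nedela count of unrooted hypermaps by their cyclic quotients \cite{MN}.

\subsection{Conventions}
Put $r=|G|$ and $\eps=(-1)^{d-1}$. Let $\nu=0$ in family (I) and $\nu=1$ in family (II); note that $\nu=1$ forces $\eps=-1$. We write $\mu$ for the M\"obius function and $\fall{N}{R}=N(N-1)\cdots(N-R+1)$. Schur polynomials $s_\lambda$ are in two variables $a,b$, and $e_1=a+b$, $e_2=ab$.

\subsection{Outline of this paper}
In \S\ref{sec:gf} we compute the only possible characters of the $C_m$, as a main term plus twisted terms. In \S\ref{sec:maj} we bound the twisted terms by polynomials with nonnegative coefficients. In \S\ref{sec:trees} we show that the main term dominates these bounds, and \S\ref{sec:proof} deduces the theorems.

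\section{The generating function of tensor squares}\label{sec:gf}

\subsection{Characters of free GTCAs}
Each cycle of an element $w\in W_n$ has a length $k$ and a cycle product $c\in G$. Let $m_{k,c}$ be the number of cycles of type $(k,c)$. Since $G$ is abelian, the centralizer of $w$ has order $\prod (kr)^{m_{k,c}}m_{k,c}!$. Take variables $p_k(c)$ and set
\[
p_w=\prod_{k,c}p_k(c)^{m_{k,c}},\qquad \ch V=\frac1{|W_n|}\sum_{w\in W_n}\tr(w\,|\,V)\,p_w .
\]
The map $\ch$ takes induction products to products. The multiplicity of an irreducible $V$ in $p_w$ is $\overline{\tr(w\,|\,V)}$. See \cite[Ch.~I, App.~B]{Mac}.

Given representations $C_n$ of $W_n\times\GL_2$ for $n\geq1$, we record torus weights by variables $q,q'$. When $\eps=-1$ we count odd vectors with a minus sign. A series in $q,q'$ and the $p_k(c)$ is the character of such a sequence exactly when the substitution $q=\eps a$, $q'=\eps b$ turns it into a nonnegative integer combination of terms $s_\lambda(a,b)\ch V$. We call such series \emph{effective}.

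If $C$ is the character of the sequence $(C_n)$, then the free GTCA that it generates has character
\[
\Exp(C):=\exp\Big(\sum_{\delta\geq1}\frac{\psi_\delta C}{\delta}\Big),\qquad
\psi_\delta:\ q\mapsto q^\delta,\quad q'\mapsto q'^{\,\delta},\quad p_k(c)\mapsto p_{k\delta}(c).
\]
Thus $\Exp$ takes effective series to effective series. By M\"obius inversion, $F=\Exp(C)$ if and only if $C=\sum_\delta\frac{\mu(\delta)}{\delta}\psi_\delta\log F$.

\subsection{The characters of configuration spaces}
Let $\omega_t(c)$ be the number of $g\in G$ with $g^t=c$, and put
\[
\alpha_{k,c}(q)=\sum_{t\mid k}\mu(t)\,\omega_t(c)\,(q^{k/t}-\nu).
\]

\begin{fact}[\textbf{Character formula} \cite{Lehrer87,Lehrer95,SW}]\label{fact:char}
For $w\in W_n$,
\[
\sum_i\eps^i q^{n-i}\tr(w\,|\,A^i_n)=\prod_{k,c}\ \prod_{i=0}^{m_{k,c}-1}\big(\alpha_{k,c}(q)+\eps\, i k r\big).
\]
\end{fact}

For even $d$ the representations are those for $d=2$. There both sides count the points of the hyperplane complement that are fixed by $w$ composed with the Frobenius of $\mathbb{F}_q$, for $q\equiv1\pmod r$. Indeed, a cycle of type $(k,c)$ has $\alpha_{k,c}(q)$ possible positions, and each earlier cycle of that type excludes $kr$ of them.

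For odd $d$ the formula says that the generating function is $\Exp(q\sum_n\ch\Lie_n)$. This is the product decomposition of \cite[Theorem A]{BG} for $\R^d$. Here $\Lie_n$ is the representation of $\sym_n$ with $\ch\Lie_n=\frac1n\sum_{\ell m=n}\mu(\ell)p_\ell^m$.

Let $F$ be the character of the sequence $A_n\otimes A_n$, with $A^i_n\otimes A^j_n$ weighted by $\eps^{i+j}q^{n-i}q'^{\,n-j}$. Traces multiply on tensor products, so
\begin{equation}\label{eq:F}
F=\prod_{k,c}\ \sum_{m\geq0}\frac{p_k(c)^m}{(kr)^m\,m!}\prod_{i=0}^{m-1}\big(\eps\alpha_{k,c}(q)+ikr\big)\big(\eps\alpha_{k,c}(q')+ikr\big).
\end{equation}
Define $C=\sum_{n\geq1} C_n$ by $F=\Exp(C)$. Theorem \ref{thm:B} is the assertion that $C$ is effective.

\subsection{The connected part}
Define polynomials $H_m(P,E,K)$ by
\begin{equation}\label{eq:H}
H_1=E,\qquad H_{m+1}=(P+mK)H_m+\sum_{\substack{i+j=m\\ i,j\geq1}}H_iH_j .
\end{equation}
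They have nonnegative coefficients and are divisible by $E$. If $P,E,K$ have degrees $1,2,1$, then $H_m$ is homogeneous of degree $m+1$.

\begin{lemma}\label{lem:log}
One has
\[
\log\sum_{m\geq0}\frac{z^m}{K^m m!}\prod_{i=0}^{m-1}(\alpha+iK)(\beta+iK)=\sum_{m\geq1}\frac{z^m}{Km}\,H_m(\alpha+\beta,\alpha\beta,K).
\]
\end{lemma}
\begin{proof}
Let $f$ be the series inside the logarithm and let $\theta=z\frac{d}{dz}$. Then $K\theta f=z(K\theta+\alpha)(K\theta+\beta)f$. Hence $H=K\theta f/f$ satisfies $H=z(K\theta H+H^2+(\alpha+\beta)H+\alpha\beta)$, which is \eqref{eq:H}.
\end{proof}

From now on we substitute $q=\eps a$ and $q'=\eps b$. For $u\geq1$ put
\[
a_u=\eps^{u+1}a^u+\nu,\qquad b_u=\eps^{u+1}b^u+\nu,
\]
and let
\[
x=a_1+b_1=e_1+2\nu,\qquad y=a_1b_1=e_2+\nu(e_1+1).
\]
For a fixed $\ell$ and divisors $t<t'$ of $\ell$, put
\[
P_t=a_{\ell/t}+b_{\ell/t},\qquad E_{t,t}=a_{\ell/t}b_{\ell/t},\qquad E_{t,t'}=a_{\ell/t}b_{\ell/t'}+a_{\ell/t'}b_{\ell/t}.
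\]

\begin{proposition}[\textbf{The character of $C_n$}]\label{prop:C}
One has
\[
C_n=\frac1{nr}\sum_{\ell m=n}\ \sum_{c\in G}\gamma_{\ell,c}\;p_\ell(c)^m,
\]
where, writing $\zeta_t=\mu(t)\omega_t(c)$,
\begin{equation}\label{eq:gamma}
\gamma_{\ell,c}=\sum_{k\mid\ell}\mu(\ell/k)\,H_m\Big(\sum_{t\mid k}\zeta_tP_t,\ \sum_{\substack{t,t'\mid k\\ t\leq t'}}\zeta_t\zeta_{t'}E_{t,t'},\ kr\Big).
\end{equation}
In particular, $\gamma_{1,c}=H_n(x,y,r)$ for every $c$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:log} with $K=kr$ to each factor of \eqref{eq:F}, and then apply $\sum_\delta\frac{\mu(\delta)}{\delta}\psi_\delta$. The monomial $p_\ell(c)^m$ arises from the pairs with $k\delta=\ell$, with denominator $\delta krm=nr$. For such a pair, $\eps\,\psi_\delta\alpha_{k,c}(q)=\sum_{t\mid k}\zeta_ta_{\ell/t}$, and likewise for $q'$.
\end{proof}

We call $\gamma_{1,c}$ the \emph{main term} and the $\gamma_{\ell,c}$ with $\ell>1$ the \emph{twisted terms}.

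\begin{example}
In family (I) with $d$ odd, $C_3=\frac13(\gamma_1p_1^3+\gamma_3p_3)$, where
\[
\gamma_1=e_2\,(s_2+2s_{11}+3s_1+2),\qquad \gamma_3=e_2\,(-s_2+s_{11}+1).
\]
The trivial and sign representations each have multiplicity $e_2(s_{11}+s_1+1)$. The standard representation has multiplicity $e_2(s_2+s_{11}+2s_1+1)$.
\end{example}

\begin{remark}
In family (I), $A_n$ is graded by set partitions, and $C_n$ collects the pairs of partitions whose join has a single block. Such pairs are decorated connected bipartite graphs with $n$ labelled edges. An automorphism of a connected hypermap permutes its edges freely, which explains why only the monomials $p_\ell^m$ occur.
\end{remark}

\section{Bounding the twisted terms}\label{sec:maj}

Throughout this section $n=\ell m$ and $\ell>1$.

\subsection{Schur majorants}
For real symmetric polynomials in $a,b$, write $f\preceq g$ if $g-f$ has nonnegative Schur coefficients. Let $|f|$ be obtained from $f$ by replacing each Schur coefficient by its absolute value. Then $|f+g|\preceq|f|+|g|$ and $|fg|\preceq|f|\,|g|$.

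For $u\geq2$ we have $a^u+b^u=s_u-s_{u-1,1}$ and $e_1s_{u-1}=s_u+e_2s_{u-2}$. It follows that
\begin{equation}\label{eq:basic}
|a^u+b^u|\preceq e_1^u\quad(u\geq1),\qquad\qquad e_1^u\preceq s_u+(u-1)\,e_2e_1^{u-2}\quad(u\geq2).
\end{equation}

\begin{lemma}\label{lem:PE}
For $t\leq t'$ one has $|P_t|\preceq x^{\ell/t}$ and $|E_{t,t'}|\preceq y^{\ell/t'}x^{\ell/t-\ell/t'}$.
\end{lemma}
\begin{proof}
For $u>v\geq1$, the first inequality in \eqref{eq:basic} gives
\begin{gather*}
|a_u+b_u|\preceq e_1^u+2\nu,\qquad |a_ub_u|\preceq e_2^u+\nu(e_1^u+1),\\
|a_ub_v+a_vb_u|\preceq e_2^ve_1^{u-v}+\nu(e_1^u+e_1^v+2),
\end{gather*}
and the first two bounds also hold for $u=1$. As polynomials in $e_1,e_2$, the right sides are at most $x^u$, $y^u$ and $y^vx^{u-v}$, coefficient by coefficient.
\end{proof}

\subsection{Admissible monomials}
Let $t\leq t'$ run over the squarefree divisors of $\ell$. Regard $P_t$, $E_{t,t'}$ and $K$ as symbols, and expand
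\begin{equation}\label{eq:expand}
H_m\Big(\sum_tP_t,\ \sum_{t\leq t'}E_{t,t'},\ K\Big)
\end{equation}
into monomials. The \emph{marks} of a monomial are the subscripts greater than $1$ that occur in it, listed with multiplicity as $t_1,\dots,t_\sigma$. We write $\rho$ for its exponent of $K$.

\begin{definition}[\textbf{The majorant $T_\ell$}]
A monomial is \emph{admissible} if $\rho\geq1$ or $\operatorname{lcm}(t_1,\dots,t_\sigma)=\ell$. For squarefree $\ell$, the admissible monomial $S_\ell:=E_{1,\ell}P_1^{m-1}$ is called the \emph{star}; its coefficient is $1$.

Let $T_\ell(x,y)$ be the sum of the admissible terms of \eqref{eq:expand} other than the star, after the substitution
\[
P_t\mapsto x^{\ell/t},\qquad E_{t,t'}\mapsto y^{\ell/t'}x^{\ell/t-\ell/t'},\qquad K\mapsto\ell .
\]
\end{definition}

Give $x$ degree $1$ and $y$ degree $2$. After substitution a monomial has degree $n+1-R$, where
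\[
R=\sum_{i=1}^\sigma\Big(\ell-\frac{\ell}{t_i}\Big)+\ell\rho-(\ell-1).
\]
Each mark contributes at least $\ell/2$ to the sum. So the admissible monomials come in three kinds:
\begin{itemize}
\item $\rho=0$ and the only mark is $\ell$; then $R=0$;
\item $\rho=0$ and $\sigma\geq2$; then $R\geq\sigma-1$;
\item $\rho\geq1$; then $R\geq\sigma+\rho$.
\end{itemize}
The first two kinds occur only for squarefree $\ell$. Write $T_\ell=T^0_\ell+T'_\ell+T''_\ell$ accordingly. Let $T_\ell(x,y;r)$ be the homogenization of $T_\ell$, in which a term of degree $n+1-R$ is multiplied by $r^R$.

\begin{lemma}[\textbf{Majorization}]\label{lem:maj}
Only admissible monomials contribute to $\gamma_{\ell,c}$, and
\[
\frac1r\sum_{c\in G}|\gamma_{\ell,c}|\ \preceq\ \mu(\ell)^2\,|S_\ell|+T_\ell(x,y;r).
\]
\end{lemma}
\begin{proof}
Let $\lambda$ be the least common multiple of the marks of a monomial. The monomial occurs in the $k$-th summand of \eqref{eq:gamma} exactly when $\lambda\mid k$. Its contribution to $\gamma_{\ell,c}$ is therefore its term in \eqref{eq:expand}, with $K^\rho$ replaced by
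\[
r^\rho\prod_i\zeta_{t_i}\sum_{\lambda\mid k\mid\ell}\mu(\ell/k)k^\rho=(r\ell)^\rho\prod_i\zeta_{t_i}\prod_{p\mid\ell/\lambda}(1-p^{-\rho}).
\]
The last product runs over primes. It lies in $[0,1]$ and vanishes for inadmissible monomials.

Since $0\leq\omega_t(c)\leq r$ and $\sum_c\omega_t(c)=r$, the average over $c$ of $\prod_i|\zeta_{t_i}|$ is at most $r^{\max(\sigma-1,0)}$. For all three kinds of admissible monomial, $\rho+\max(\sigma-1,0)\leq R$. Now apply Lemma \ref{lem:PE} to every monomial except the star.
\end{proof}

\subsection{The stars}
Lemma \ref{lem:PE} gives $|S_\ell|\preceq yx^{n-1}$. This monomial has coefficient only $1$ in the main term, so the stars need a separate argument when $n$ has several prime factors.

\begin{lemma}\label{lem:star}
For $n\geq2$ there is a number $N$ such that
\[
\sum_{1<\ell\mid n}\mu(\ell)^2\,|S_\ell|\ \preceq\ yx^{n-1}+\frac{(n-2)^2}{2}\,y^2x^{n-3}+N(s_n+s_{n,1}).
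\]
\end{lemma}
\begin{proof}
Bound the summand with the smallest $\ell$ by $yx^{n-1}$. There are at most $(n-2)/2$ other summands. If there are any, then $n\geq6$ and they have $\ell\geq3$. For these it suffices to show
\[
|S_\ell|\preceq s_n+s_{n,1}+(n-2)\,y^2x^{n-3}.
\]
When $\nu=0$ this follows from $|S_\ell|\preceq e_2e_1^{n-1}$ and \eqref{eq:basic}.

When $\nu=1$, the proof of Lemma \ref{lem:PE} gives
\[
|S_\ell|\preceq(e_2e_1^{\ell-1}+e_1^\ell+x)(e_1^\ell+2)^{m-1}.
\]
Here $(e_1^\ell+2)^{m-1}\preceq e_1^{n-\ell}+2(m-1)x^{n-2\ell}$. Using $2\preceq x$ and $\ell\geq3$, we get
\[
|S_\ell|\preceq e_2e_1^{n-1}+e_1^n+\big[(m-1)(e_2+e_1)+e_1+2\big]x^{n-3}.
\]
By \eqref{eq:basic}, the right side is at most
\[
s_{n,1}+s_n+\big[(n-2)e_2^2+(n-1)e_1e_2+(m-1)e_2+me_1+2\big]x^{n-3}.
\]
The bracket is at most $(n-2)(e_2+e_1+1)^2=(n-2)y^2$.
\end{proof}

\section{Counting trees}\label{sec:trees}

In this section $x$ and $y$ are independent variables, and $\leq$ between polynomials is meant coefficientwise. Our goal is the following.

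\begin{proposition}[\textbf{The main term dominates}]\label{prop:main}
For every $n\geq2$,
\[
\sum_{1<\ell\mid n}T_\ell(x,y)+yx^{n-1}+\frac{(n-2)^2}{2}\,y^2x^{n-3}\ \leq\ H_n(x,y,1).
\]
\end{proposition}

\subsection{Motzkin coefficients}
Both sides will be compared with the numbers
\[
M(i,j)=\frac{(i+2j)!}{i!\,j!\,(j+1)!}=\binom{i+2j}{i}\operatorname{Cat}_j ,
\]
where $\operatorname{Cat}_j$ is the Catalan number.

\begin{lemma}[\textbf{Growth of $M$}]\label{lem:M}
Let $N=i+2j$.
\begin{enumerate}
\item $M$ is nondecreasing in both arguments. The ratio
\[
\frac{M(i,j+1)}{M(i,j)}=\frac{(N+1)(N+2)}{(j+1)(j+2)}
\]
is at least $2$ if $j\geq1$, and at least $5/2$ if $j\geq2$.
\item If $J\geq2j+1$, then $M(i,J)\geq\frac5{12}(N+1)(N+2)\,2^{J-2j-1}M(i,j)$.
\item If $J\geq1$, then $M(2i+1,J)\geq3M(i,J)$ and $M(2i+2,J)\geq4M(i,J)$. If $J\geq2$ and $i\geq1$, then $M(2i,J)\geq3M(i,J)$.
\end{enumerate}
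\end{lemma}
\begin{proof}
Part (1) follows from $N\geq2j$. For (2), raise the second argument one step at a time. The first step contributes the ratio in (1). The next $j$ steps contribute at least $(5/2)^j\geq\frac5{12}(j+1)(j+2)$, and each remaining step contributes at least $2$.

For (3), the ratio $M(I,J)/M(i,J)$ with $I\geq i$ is nondecreasing in $J$. At $J=1$ it equals $\frac{(I+1)(I+2)}{(i+1)(i+2)}$. At $J=2$ and $I=2i$ it equals $\frac{4(2i+1)(2i+3)}{(i+3)(i+4)}$.
\end{proof}

\begin{lemma}[\textbf{Upper bound}]\label{lem:upper}
The coefficient of $K^\rho$ in $H_m(P,E,K)$ is at most
\[
\binom{m-1}{\rho}\Big(\frac m2\Big)^{\rho}\sum_{i+2j=m-1-\rho}M(i,j)\,P^iE^{j+1},
\]
with equality for $\rho=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:H}, $H_m$ is a sum over rooted plane trees on $m$ vertices in which every vertex has at most two children. A leaf has weight $E$ and a vertex with two children has weight $1$. A vertex with one child and $D$ proper descendants has weight $P+DK$.

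List the vertices in preorder and number the positions $m-1,\dots,1,0$. The vertex in position $p$ has at most $p$ proper descendants. A tree with $j+1$ leaves is determined by two independent choices: one of $\operatorname{Cat}_j$ full binary trees, and the set of $m-1-2j$ positions in $\{1,\dots,m-1\}$ held by vertices with one child.

So the coefficient of $K^\rho P^iE^{j+1}$ is at most $M(i,j)$ times the $\rho$-th elementary symmetric function of $1,\dots,m-1$, with equality for $\rho=0$. Maclaurin's inequality bounds that symmetric function by $\binom{m-1}{\rho}(m/2)^\rho$.
\end{proof}

Put $h_n=H_n(x,y,1)/y$. It has degree $n-1$, and we let $h_n^-$ be the sum of its terms of degree at most $n-2$. Put also
\[
\xi=x+1,\qquad \eta=x+y+1,\qquad Z_N=\sum_{I+2J=N}M(I,J)\,\xi^I\eta^J .
\]

\begin{lemma}[\textbf{Lower bound}]\label{lem:lower}
For $1\leq R\leq n-1$ one has $h_n^-\geq\fall{n-1}{R}\,Z_{n-1-R}$. Moreover, $h_n^-\geq\binom{n-1}2\xi^{n-2}$.
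\end{lemma}
\begin{proof}
By \eqref{eq:H}, the series $Q=\sum_Nh_{N+1}z^N$ is the unique solution of
\[
Q=1+z(\xi+\theta)Q+yz^2Q^2 .
\]
Let $Q'$ be the solution of $Q'=1+z(\xi+2+\theta)Q'+\eta z^2Q'^2$. Substitution shows that
\[
Q=\frac1{1-\xi z-\eta z^2Q'},
\]
which is one step of Gauss's continued fraction. The series $Z=\sum_NZ_Nz^N$ satisfies $Z=1+\xi zZ+\eta z^2Z^2$, by the case $\rho=0$ of Lemma \ref{lem:upper}. Hence $Q'\geq Z$, and so $Q\geq1/(1-\xi z-\eta z^2Z)=Z$. That is, $h_{N+1}\geq Z_N$.

The recursion \eqref{eq:H} also gives $h_n\geq(x+n-1)h_{n-1}$. Therefore
\[
h_n\geq\fall{n-1}{R}\,h_{n-R}\geq\fall{n-1}{R}Z_{n-1-R},\qquad h_n\geq\prod_{t=0}^{n-2}(\xi+t)\geq\binom{n-1}2\xi^{n-2}.
\]
Both lower bounds have degree at most $n-2$, so they are lower bounds for $h_n^-$.
\end{proof}

\subsection{The top degree}\label{subsec:top}
We first prove Proposition \ref{prop:main} in degree $n+1$. Divide by $y$. By Lemma \ref{lem:upper}, the top degree part of $h_n$ is $\sum_{I+2J=n-1}M(I,J)x^Iy^J$.

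For squarefree $\ell$, placing the single mark on a factor $P$ or on a factor $E$ gives
\[
\frac{T^0_\ell}{y}=\sum_{i+2j=m-1} i\,M(i,j)\,x^{\ell(i-1)+1}y^{\ell(j+1)-1}+\sum_{\substack{i+2j=m-1\\ j\geq1}}(j+1)M(i,j)\,x^{\ell i+\ell-1}y^{\ell j}.
\]
The omitted term $j=0$ is the star. The monomials displayed here are pairwise distinct. We compare the coefficient of each $x^Iy^J$ with $M(I,J)$, using Lemma \ref{lem:M}.
\begin{itemize}
\item In the first sum $m\geq2$ and $iM(i,j)=(m-1)M(i-1,j)$. Parts (2) and (3) give $M(I,J)\geq\frac54(m-1)m\,2^{\ell-2}M(i-1,j)$. The ratio is at most $\frac25\,2^{2-\ell}$.
\item In the second sum, parts (1) and (3) give $M(I,J)\geq3\cdot2^{(\ell-1)j}M(i,j)$. The ratio is at most $\frac13\,2^{2-\ell}$.
\end{itemize}
Summing over $\ell\geq2$ gives at most $4/5$, which settles all $J\geq2$.

For $J=1$ only $\ell=2$ contributes, with coefficient $(n-2)/2$, and
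\[
\frac{n-2}2+\frac{(n-2)^2}2=\binom{n-1}2=M(n-3,1).
\]
For $J=0$ both sides of the proposition have coefficient $1$.

\subsection{The lower degrees}
It remains to prove
\begin{equation}\label{eq:lower}
\sum_{1<\ell\mid n}\frac{T'_\ell+T''_\ell}{y}\ \leq\ h_n^- .
\end{equation}

\subsubsection*{Small $n$}
If $n$ is prime, the left side is $1$ and the constant term of $h_n^-$ is $(n-1)!$. For $n=4$ and $n=6$ we use $H_2=E(P+K)$ and $H_3=E\big((P+K)(P+2K)+E\big)$. For $n=4$, inequality \eqref{eq:lower} reads
\[
2x^2+3x+2+2y\ \leq\ 6x^2+11x+6+5y .
\]
For $n=6$, the divisors $\ell=2,3,6$ contribute respectively
\begin{gather*}
3x^4+9x^3+13x^2+14x+8+y(8x^2+8x+9)+2y^2,\\
2x^3+3x^2+x+3+3y^2,\qquad\qquad x^2+x+1+xy .
\end{gather*}
Their sum is at most
\[
h_6^-=15x^4+85x^3+225x^2+274x+120+y(75x^2+182x+141)+22y^2 .
\]

From now on $n\geq8$. Say that a polynomial $U$ has \emph{cost} $w$ if $U\leq\frac{w}{n-1}h_n^-$. We must show that the summands of \eqref{eq:lower} have total cost at most $n-1$. After the substitution defining $T_\ell$, one has
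\begin{equation}\label{eq:coarse}
\sum_tP_t\leq\xi^\ell,\qquad \sum_{t\leq t'}E_{t,t'}\leq y\,\eta^{\ell-1},
\end{equation}
because the summands on the left are distinct monomials, each of which occurs on the right. We also use $y\leq\eta$.

\begin{lemma}[\textbf{Terms with $\rho\geq1$}]\label{lem:rho}
The polynomial $T''_\ell/y$ has cost $18/5$ if $\ell=2$, and cost $\frac54\,\ell\,2^{2-\ell}$ if $\ell\geq3$. It is zero if $\ell=n$.
\end{lemma}
\begin{proof}
Fix $\rho$ with $1\leq\rho\leq m-1$, and put $v=m-\rho$ and $R=\ell(\rho-1)+1$. By Lemma \ref{lem:upper} and \eqref{eq:coarse}, the part of $T''_\ell/y$ with this $\rho$ is at most
\[
\binom{m-1}\rho\Big(\frac n2\Big)^\rho\sum_{i+2j=v-1}M(i,j)\,\xi^{\ell i}\eta^{\ell(j+1)-1}.
\]
These products $\xi^I\eta^J$ are distinct and satisfy $I+2J=n-1-R$. By Lemma \ref{lem:M}(2), $M(I,J)\geq\frac5{12}v(v+1)2^{\ell-2}M(i,j)$. So by Lemma \ref{lem:lower} this part has cost
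\[
w_\rho=\frac{12}5\,2^{2-\ell}\,\frac{(n-1)\binom{m-1}\rho(n/2)^\rho}{v(v+1)\,\fall{n-1}{R}}.
\]
We have $w_1=\frac65\,\ell\,2^{2-\ell}$, and for $v\geq2$
\[
\frac{w_{\rho+1}}{w_\rho}=\frac{\ell m(v+1)}{2(\rho+1)\,\fall{\ell v+\ell-2}{\ell}},\qquad \frac{m}{v(\rho+1)}\leq\frac{\rho+2}{2(\rho+1)}.
\]

If $\ell=2$, the ratio is $\frac{m}{v(\rho+1)}\cdot\frac{v+1}{2(2v-1)}$. For $\rho\geq2$ this is at most $\frac23\cdot\frac12$. For $\rho=1$ we have $v\geq3$, and it is at most $\frac4{15}$. Hence $\sum w_\rho\leq\frac32w_1=\frac{18}5$.

If $\ell\geq3$, the falling factorial is at least $(\ell v+1)(\ell v)(\ell v-1)$. The ratio is then at most $\frac{3(v+1)}{8(9v^2-1)}<\frac1{25}$, so $\sum w_\rho\leq\frac{25}{24}w_1$.
\end{proof}

\begin{lemma}[\textbf{Terms with two marks}]\label{lem:two}
The polynomial $T'_\ell/y$ is zero if $4\mid\ell$. Otherwise it has cost
\[
\frac35+\frac n{n-2}\ \ \text{if }\ell=2,\qquad \frac{m(m+1)}{2(n-2)}\ \ \text{if $\ell$ is odd},\qquad \frac65\,2^{2-\ell/2}\ \ \text{if $\ell\geq6$ is even}.
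\]
\end{lemma}
\begin{proof}
The first claim holds because marks are squarefree. Let $\ell_-=\lfloor\ell/2\rfloor$ and $\ell_+=\lceil\ell/2\rceil$. As in \eqref{eq:coarse}:
\begin{itemize}
\item the marked $P_t$ sum to at most $\xi^{\ell_-}$;
\item the marked $E_{t,t'}$ sum to at most $y\eta^{\ell_--1}\xi^{\ell_+}$;
\item the doubly marked $E_{t,t'}$ sum to at most $y\eta^{\ell_--1}$.
\end{itemize}
A monomial with at least two marks has two marked factors or a doubly marked factor. Choose these and let the other factors be arbitrary. This gives
\begin{multline}\label{eq:two}
\frac{T'_\ell}y\leq\sum_{i+2j=m-1}M(i,j)\Big[\binom i2\xi^{\ell i-2\ell_+}\eta^{\ell(j+1)-1}+(i+1)(j+1)\,\xi^{\ell i}\eta^{\ell(j+1)-1-\ell_+}\\
+\binom{j+1}2\xi^{\ell i+2\ell_+}\eta^{\ell(j+1)-1-2\ell_+}\Big].
\end{multline}
The middle term counts both the $i(j+1)$ mixed pairs and the $j+1$ choices of a doubly marked factor. The three coefficients in the bracket sum to $\binom{i+j+1}2+j+1$, so each is at most $\binom{m+1}2$.

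\emph{Odd $\ell$.} The products $\xi^I\eta^J$ in \eqref{eq:two} are distinct, since $J$ modulo $\ell$ determines the term of the bracket. Those with nonzero coefficient satisfy $I\geq i$, $J\geq j$ and $I+2J=n-3$. By monotonicity of $M$, the sum is at most $\binom{m+1}2Z_{n-3}$. Now apply Lemma \ref{lem:lower} with $R=2$.

\emph{Even $\ell$.} Here $I+2J=n-2$. By Lemma \ref{lem:lower} with $R=1$, a sum of distinct such products with coefficients at most $w\,M(I,J)$ has cost $w$. We have
\[
\binom i2M(i,j)=\binom{m-1}2M(i-2,j),\qquad \binom{j+1}2M(i,j)=\binom{m-1}2M(i,j-1).
\]
So the first and last terms of \eqref{eq:two} combine to
\[
(m-1)(m-2)\sum_{i+2j=m-3}M(i,j)\,\xi^{\ell i+\ell}\eta^{\ell(j+1)-1}.
\]
By Lemma \ref{lem:M}(2) and (3), each coefficient here is at most $\frac35\,2^{2-\ell}M(I,J)$.

The middle terms involve different products, with $I=\ell i$ and $J=\ell j+\ell/2-1$. If $\ell\geq6$, Lemma \ref{lem:M}(2) bounds their coefficients by $\frac65\,2^{2-\ell/2}M(I,J)$. This proves the claim for even $\ell\geq6$.

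Finally let $\ell=2$, so that $m\geq4$. The middle terms are $(i+1)(j+1)M(i,j)\xi^{2i}\eta^{2j}$, and there are three cases.
\begin{itemize}
\item Suppose $i,j\geq1$. Lemma \ref{lem:M}(1) and (3), together with $(j+1)(j+2)\leq6(5/2)^{j-1}$, give $M(2i,2j)\geq\frac12m(m+1)M(i,j)$. Also $(i+1)(j+1)\leq\frac18(m+2)^2\leq\frac9{40}m(m+1)$. So the coefficient is at most $\frac9{20}M(2i,2j)$.
\item Suppose $i=0$. Then $j\geq2$, and the coefficient is at most $(j+1)(2/5)^jM(0,2j)\leq\frac{12}{25}M(0,2j)$.
\item Suppose $j=0$. The term is $m\xi^{n-2}$, which has cost $n/(n-2)$ by the second bound in Lemma \ref{lem:lower}.
\end{itemize}
All terms other than the last one together have cost $3/5$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By \S\ref{subsec:top} and the small cases, it remains to add up the costs for $n\geq8$.
\begin{itemize}
\item The terms $T''_\ell$ with $\ell\geq3$ cost at most $\frac54\sum_{\ell\geq3}\ell\,2^{2-\ell}=5$.
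\item The terms $T'_\ell$ with $\ell$ odd cost at most $\frac{n^2}{n-2}\sum_{\ell\geq3\text{ odd}}\ell^{-2}<\frac{n^2}{4(n-2)}$.
\item The terms $T'_\ell$ with $\ell\geq6$ even cost at most $\frac65\big(\frac12+\frac18+\cdots\big)=\frac45$.
\item The divisor $\ell=2$ costs $\frac{21}5+\frac n{n-2}$ in all.
\end{itemize}
For odd $n\geq9$ the total is at most $5+\frac{n^2}{4(n-2)}\leq n-1$. For even $n\geq18$ it is at most $10+\frac n{n-2}+\frac{n^2}{4(n-2)}\leq n-1$. For $n=8,10,12,14,16$, adding the bounds of Lemmas \ref{lem:rho} and \ref{lem:two} over the actual divisors of $n$ gives at most
\[
6.8,\qquad 6.8,\qquad 10.6,\qquad 6,\qquad 6.8
\]
respectively. Each of these is less than $n-1$.
\end{proof}

\section{Equivariant log concavity}\label{sec:proof}

\subsection{The $\GL_2$-symmetry}
We return to $x=e_1+2\nu$ and $y=e_2+\nu(e_1+1)$, both of which are Schur positive.

\begin{proof}[Proof of Theorem \ref{thm:B}]
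We show by induction on $n$ that $C_n$ is effective and that the diagonal subgroup $G\leq W_n$ acts trivially on it. The series $C_1$ is $y$ times the trivial representation. Let $n\geq2$.

The series $C_n$ is the difference of the $n$-th terms of $F$ and of $\Exp(C_1+\dots+C_{n-1})$. So it is a virtual representation with integer multiplicities. The diagonal $G$ acts trivially on the first of these terms, because in family (II) it lies in the connected group $\C^\times$, which acts on the configuration space by scaling. It acts trivially on the second by induction. Hence only irreducibles $V$ with trivial action of the diagonal $G$ can occur in $C_n$.

Let $V$ be such an irreducible, and let $f_V(a,b)$ be its multiplicity in $C_n$. The diagonal elements have trace $\dim V$, and every trace has absolute value at most $\dim V$. Proposition \ref{prop:C} therefore gives
\[
f_V\ \succeq\ \frac{\dim V}{n}\Big(H_n(x,y,r)-\sum_{1<\ell\mid n}\frac1r\sum_{c\in G}|\gamma_{\ell,c}|\Big).
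\]
Since $H_n$ is homogeneous, Proposition \ref{prop:main} remains true with $T_\ell(x,y;r)$ and $H_n(x,y,r)$ in place of $T_\ell(x,y)$ and $H_n(x,y,1)$. Combining it with Lemmas \ref{lem:maj} and \ref{lem:star}, we find
\[
f_V\ \succeq\ -\frac{N\dim V}{n}\,(s_n+s_{n,1}).
\]
So every Schur coefficient of $f_V$ is nonnegative, except possibly those of $s_n$ and $s_{n,1}$.

We compute these two directly. A monomial $x^Iy^J$ with $J\geq1$ and $I+2J\leq n+1$ has degree at most $n$ in $a$, with equality only for $yx^{n-1}$. Each $P_t$ and $E_{t,t'}$ has the same degree in $a$ as its majorant. So $C_n$ has degree at most $n$ in $a$. Only the stars and the monomial $yx^{n-1}$ of the main term contribute to the coefficient of $a^n$, which is
\[
(b+\nu)\cdot\frac1{nr}\sum_{\ell m=n}\ \sum_{g\in G}\mu(\ell)\,\eps^{n-m}\,p_\ell(g^\ell)^m .
\]
The second factor is the character of a representation induced from $G\times\sym_n$ to $W_n$. Here $G$ acts trivially, and $\sym_n$ acts by $\Lie_n$, twisted by the sign when $\eps=-1$. The coefficients of $s_{n,1}$ and $s_n$ in $C_n$ are those of $a^nb$ and $a^n$. They are therefore this representation and $\nu$ times it.

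Thus $C$ is effective, and $F=\Exp(C)$ is the character of the free GTCA that it generates.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $j\leq k\leq n$, the coefficient of $s_{n-j,\,n-k}$ in $\sum_{i,i'}a^{n-i}b^{n-i'}[A^i_n\otimes A^{i'}_n]$ is
\[
[A^j_n\otimes A^k_n]-[A^{j-1}_n\otimes A^{k+1}_n].
\]
By Theorem \ref{thm:B} this is the class of a representation of $W_n$. Hence $A^{j-1}_n\otimes A^{k+1}_n$ embeds in $A^j_n\otimes A^k_n$. For $k>n$ both spaces vanish. Iterating gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By \cite[\S6.4]{CEF}, each $A^j_\bullet$ is an $\FIs$-module, and hence so is $A^j_\bullet\otimes A^k_\bullet$. By \cite[Theorem 4.1.5]{CEF}, it is freely generated by a sequence $U^{j,k}_\bullet$ of representations of the symmetric groups.

In family (I) we have $C_1=ab\,p_1$. So the generating function of the $U^{j,k}_n$, weighted by $a^{n-j}b^{n-k}$, is
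\[
F/\Exp(C_1)=\Exp(C_2+C_3+\cdots).
\]
This series is effective. As in the previous proof, $U^{i,l}_n$ embeds in $U^{j,k}_n$ for every $n$. These embeddings generate the required embedding of free modules.
\end{proof}

\end{document}
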